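# Hodge gaps and hypergeometric supercongruences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We realize the crystalline Frobenius of a hypergeometric motive by an operator on the summands of truncated hypergeometric series. This proves the conjecture of Roberts and Rodriguez Villegas that gaps in the Hodge numbers produce supercongruences, for all good primes larger than the length of the series. At ordinary primes we prove a converse. Mortenson's congruence modulo $p^5$ follows. We also prove Zudilin's supercongruence modulo $p^3$, and its extension modulo $p^{3s}$, for every hypergeometric series for $1/\pi$ at a CM point. This includes supersingular primes and primes at which the parameter reduces to the singular point $1$.

## 1. Introduction

Fix $d\ge2$ and rationals $\alpha_1,\dots,\alpha_d\in(0,1)$ with least common denominator $m$. Assume that this multiset is stable modulo $\mathbb Z$ under multiplication by integers prime to $m$. Then $\sum\alpha_i=d/2$. Put
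$$A(n)=\frac{(\alpha_1)_n\cdots(\alpha_d)_n}{n!^d},\qquad S_N(f)=S_N(f;t)=\sum_{n=0}^{N-1}f(n)A(n)t^n .$$
The series $F(t)=\sum A(n)t^n$ is a period of a hypergeometric motive whose Frobenius traces are finite hypergeometric sums [BCM, Ka]. Write $\mathbb H_t$ for its $p$-adic realization, which is constructed in §3.

Goodson [Go] proved that the truncated period of a Dwork K3 surface is congruent modulo $p$ to its trace of Frobenius, and asked how far this phenomenon extends. Often such congruences hold modulo much higher powers of $p$. Two general conjectures predict when.

**Hodge gaps.** Let $t=\pm1$. Suppose that a submotive has $h^{0,d-1}=1$ and that its next nonzero Hodge number is $h^{r,d-1-r}$. Roberts and Rodriguez Villegas [RRV, Conjecture 1] conjectured that, if $p\nmid m$ and $S_p(1)$ is a unit, then
$$S_{p^s}(1)/S_{p^{s-1}}(1)\equiv\gamma\pmod{p^{rs}}\qquad(s\ge1),\tag{1.1}$$
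where $\gamma$ is the unit root. One instance with $s=1$ is Mortenson's conjecture, stated in [FOP], that for all odd primes $p$
$$\sum_{n=0}^{p-1}\frac{(1/2)_n^6}{n!^6}\equiv a_p(f_6)\pmod{p^5}.\tag{1.2}$$
Here $f_6=q+20q^3-74q^5+\cdots$ is the newform of weight 6 and level 8.

The case $r=1$ of (1.1) is due to Dwork [Dw1]. The best further results known to me are these.

- Long, Tu, Yui and Zudilin [LTYZ] proved the case $s=1$, $r=3$ for the fourteen rigid Calabi–Yau threefolds.
- Osburn, Straub and Zudilin [OSZ] proved (1.2) modulo $p^3$.
- Beukers and Delaygue [BD] obtained congruences modulo $p^2$ for $\alpha=(\frac12,\dots,\frac12)$ of any length.
- Fu [Fu], building on [BV], derived congruences modulo $p^{2s}$ for expansion coefficients from a rank two factor, under ordinarity hypotheses.

**Series for $1/\pi$.** Let $\alpha=(\frac12,\frac1\nu,1-\frac1\nu)$ with $\nu\in\{2,3,4,6\}$. Then $t$ is a modular function of a period ratio $\tau$. We call $t$ a *CM value* if $\tau$ is imaginary quadratic. Ramanujan's series for $1/\pi$ and their classical extensions arise at CM values. Extending examples of Van Hamme, Zudilin [Zu] conjectured that such series with rational coefficients obey the rule
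$$\sum_{n\ge0}(a+bn)A(n)t^n\in\mathbb Q^\times\frac{\sqrt D}{\pi}\quad\Longrightarrow\quad S_p(a+bx)\equiv a\Big(\frac{-D}p\Big)p\pmod{p^3}.\tag{1.3}$$
Guillera [Gu] extended the conjecture to irrational series. Swisher [Sw] and Sun [Su] proposed extensions modulo $p^{3s}$.

Individual series have been treated by WZ pairs and $q$-analogues [Zu, GZ]. The general results known to me are a congruence modulo $p^2$ [CDLNS] and Beukers' congruence modulo $p^3$ [Be]. The latter requires $p$ to split in the CM field.

### Results

Throughout, $p\nmid m$ is an odd prime and $v$ is the $p$-adic valuation. Let $W$ be the ring of integers of a finite unramified extension of $\mathbb Q_p$, with Frobenius $\sigma$. For $t\in W^\times$, call $(p,t)$ *good* in the following two cases.

- **(G)** $t\not\equiv1\pmod p$, and either $p>d$ or $t=-1$. Put $\delta=d$ and $h_i=i$ for $0\le i<d$.
- **(C)** $t=1$ and $p>d$. Put $\delta=d-1$, and let $h_0<\dots<h_{d-2}$ be the integers in $[0,d-1]$ other than $\lfloor d/2\rfloor$.

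For good $(p,t)$ with $t\in\mathbb Q$, we shall see that $\mathbb H_t$ is crystalline with Hodge–Tate weights $h_0,\dots,h_{\delta-1}$. Our convention is that $\mathbb Q_p(-1)$ has Hodge–Tate weight 1.

**Theorem A.** *Let $t\in\mathbb Q$ and let $(p,t)$ be good. Let $Q\ne0$ be a quotient of $\mathbb H_t$ as a representation of $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Let $j<r$ be its two smallest Hodge–Tate weights, with $r=d$ if $\dim Q=1$. Let $\sum c_kT^k$ and $a_p$ be the characteristic polynomial and trace of its crystalline Frobenius.*

*There is a monic $P\in\mathbb Z_p[x]$ with $h_{\deg P}=j$ such that the following hold for all $N\ge1$. In particular $P=1$ if $j=0$.*

*(a) $\sum_k c_kS_{p^kN}(P)\equiv0\pmod{(pN)^dA(N)}$.*

*(b) $S_p(P)\equiv a_pP(0)\pmod{p^r}$.*

*(c) If $v(a_p)=j$, then Frobenius has a unique eigenvalue $\gamma$ of valuation $j$, and*
$$S_{pN}(P)\equiv\gamma S_N(P)\pmod{(pN)^r}.$$

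For $Q=\mathbb H_t$, part (b) is the congruence between period and trace studied in [Go]. Part (a) refines it to a congruence involving the entire Frobenius polynomial.

At ordinary primes, Hodge gaps are the only source of these supercongruences.

**Theorem B.** *Let $t\in\mathbb Q$ and let $(p,t)$ be good. Suppose that the Frobenius slopes of $\mathbb H_t$ are $h_0,\dots,h_{\delta-1}$, and let $\gamma$ be the unit root. Let $1\le r\le d$. If $S_{pN}(1)\equiv\gamma S_N(1)\pmod{(pN)^r}$ for all $N$, then $\mathbb H_t$ has a local quotient whose Hodge–Tate weights are $0$ and the $h_i\ge r$.*

**Corollary C.**

1. *Conjecture (1.1) holds for $t=-1$ and all odd $p\nmid m$, and for $t=1$ and all $p>d$ with $p\nmid m$.*
2. *For $t=1$ and these primes, it holds with $r=3$ for the fourteen rigid Calabi–Yau threefolds, and with $r=5$ for $\alpha=(\frac12,\dots,\frac12)$, $d=6$.*
3. *Mortenson's conjecture (1.2) holds for every odd prime.*

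**Theorem D.** *Let $\alpha=(\frac12,\frac1\nu,1-\frac1\nu)$, let $t\neq0,1$ be a CM value, and let $P=a+bx\in\overline{\mathbb Q}[x]$ satisfy*
$$\sum_{n\ge0}P(n)A(n)t^n\in\mathbb Q^\times\cdot\frac1{\pi i}.$$
*A divergent sum is interpreted by analytic continuation. Let $p\ge5$, and suppose that $a,b,t,t^{-1}\in W$ under an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Then for all $N\ge1$,*
$$S_{pN}(P)\equiv p\,\sigma\big(S_N(P)\big)\pmod{(pN)^3A(N)}.$$

Dividing the series in (1.3) by $\sqrt{-D}$ and taking $N=1$ gives Zudilin's conjecture. Taking $N=p^{s-1}$ gives its extension modulo $p^{3s}$. For example, the partial sums of the Chudnovsky series,
$$C_N=\sum_{n<N}\frac{(6n)!}{(3n)!\,n!^3}\,\frac{545140134n+13591409}{(-640320)^{3n}},$$
satisfy $C_{pN}\equiv\big(\frac{-10005}{p}\big)pC_N\pmod{(pN)^3}$ for every $p\nmid640320$ and every $N$.

We do not prove (1.1) for $p=2$, or for $t=1$ and $p\le d$.

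### Method

Grouping terms by their last base-$p$ digit gives an operator $U$ with $S_{pN}(f)=S_N(Uf)$. We show that $U$ is Frobenius modulo telescoping summands, and that the filtration by degree is the Hodge filtration. Telescoping summands contribute only multiples of $N^d$.

The link between Mellin transforms, $p$-adic gamma functions and Frobenius is Dwork's Boyarsky principle [Dw2]. A digit operator modulo telescoping is also used, for one particular sequence, in [TS]. The varieties in §3 are those of Asakura [As].

## 2. The operator on summands

Let $\mathcal R$ be the ring of overconvergent series, that is, of $\sum c_ix^i\in W[[x]]$ with $\liminf v(c_i)/i>0$. An element $f\in\mathcal R$ is determined by its values on $\mathbb N$, hence by the sums $S_N(f;t)\in W$. Define
$$\Delta_tR(x)=t\prod_i(x+\alpha_i)\,R(x+1)-x^dR(x).$$
Telescoping gives
$$S_N(\Delta_tR;t)=N^dA(N)t^NR(N).\tag{2.1}$$

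For $\beta\in\mathbb Z_p$ write $\beta+b=p\beta'$ with $0\le b<p$. Put
$$q_b(y)=\frac{(-1)^b\,b!}{y(y-1)\cdots(y-b)}.$$

**Lemma 1.** *For $0\le a<p$ there is $g_{\beta,a}\in\mathbb Z_p[[y]]$ such that*
$$\frac{(\beta)_{a+pn}}{(a+pn)!}=g_{\beta,a}(pn)\frac{(\beta')_n}{n!}\quad(n\ge0),\tag{2.2}$$
$$g_{\beta,a}(y)\equiv y(1-y^{p-1})^{\beta'}q_b(y+a)\pmod p.\tag{2.3}$$

*Proof.* First let $a=0$ and let $\beta$ be a positive integer. Since $(\beta)_n/n!=\prod_{0<l<\beta}(1+n/l)$, equation (2.2) holds with
$$g_{\beta,0}(y)=\prod_{0<l<\beta,\ p\nmid l}(1+y/l).$$
Modulo $p$ this is $(1-y^{p-1})^{\beta'}/\prod_{l=1}^b(1-y/l)$, which is (2.3).

The product $\Pi_k$ of $1+y/l$ over a reduced residue system modulo $p^k$ is well defined modulo $p^k$, and $\Pi_{k+1}\equiv\Pi_k^p\pmod{p^k}$. By induction $\Pi_k\equiv1$ modulo $(p,y)^{k-1}$. Hence $\beta\mapsto g_{\beta,0}$ extends continuously to $\mathbb Z_p$, and both formulas persist.

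Finally put $g_{\beta,a}=g_{\beta,0}\cdot(\beta+y)_a/(1+y)_a$, and use $q_b(y+1)/q_b(y)\equiv(y+\beta)/(y+1)$. ∎

The map $\beta\mapsto\beta'$ permutes the $\alpha_i$. Put $g_a=\prod_ig_{\alpha_i,a}$ and $\kappa=t^p/\sigma(t)\in1+pW$. Define operators on $\mathcal R$ by
$$Uf=\kappa^x\sum_{a=0}^{p-1}t^ag_a(px)f(a+px),\qquad U'R=p^d\kappa^xg_0(px)R(px).$$
Then
$$S_{pN}(f;t)=S_N(Uf;\sigma t),\qquad U\Delta_t=\Delta_{\sigma t}U'.\tag{2.4}$$
The first identity follows from (2.2). For the second, apply every $S_N$ to both sides and use (2.1).

Set $M=\bigoplus_{i<\delta}Wx^i$ and $M^+=\bigoplus_{i<\delta}p^{h_i}Wx^i$.

**Proposition 2.** *If $(p,t)$ is good, then $UM\subset M^++p^d\Delta_{\sigma t}\mathcal R$.*

*Proof.* Let $f\in M$ and write $Uf=\sum c_ix^i$.

*Case (G).* We have $v(c_i)\ge i-v(i!)$, and $v(c_i)\ge i$ if $t=-1$. Thus $v(c_i)\ge\min(i,d)$. The polynomial $\Delta_{\sigma t}x^k$ has degree $k+d$ and unit leading coefficient. Division therefore gives $\mathcal R=M+\Delta_{\sigma t}\mathcal R$, and the claim follows.

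*Case (C).* Now $\kappa=1$, so $v(c_i)\ge i$. We first show that
$$v(c_i)\ge i+1\qquad\text{for }\lfloor d/2\rfloor\le i\le p-2.\tag{2.5}$$
Write $\alpha_i+b_i=p\alpha_i'$. Then $\sum b_i=(p-1)d/2$, so $q=\prod q_{b_i}$ has degree $-(p+1)d/2$. By (2.3),
$$\sum_ag_a(y)f(a+y)\equiv y^d(1-y^{p-1})^{d/2}\,\Phi(y)\pmod p,\qquad\Phi(y)=\sum_{a\in\mathbb F_p}(qf)(y+a).$$
In characteristic $p$, summation over these translates is the $(p-1)$-st finite difference. Hence
$$\deg\Phi\le(d-2)-\tfrac12(p+1)d-(p-1)<-\tfrac12p(d+1).$$
Also $\Phi$ is invariant under $y\mapsto y+1$, and its poles lie in $\mathbb F_p$ and have order at most $d$. So $\Phi$ is a linear combination of the $(y-y^p)^{-k}$ with $(d+1)/2<k\le d$. Modulo $(p,y^{p-1})$, the series $\sum_ag_a(y)f(a+y)$ is therefore a polynomial of degree less than $\lfloor d/2\rfloor$. Setting $y=px$ proves (2.5). In particular $\sum_{i\le d-2}c_ix^i\in M^+$.

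It remains to treat the tail. The polynomial $\Delta_1x^{k-1}$ has leading term $(d/2+k-1)x^{d+k-2}$. By induction,
$$(d/2)_k\,x^{d+k-2}\in M+\Delta_1W[x]_{<k}\qquad(k\ge1).\tag{2.6}$$
Moreover
$$v\big((d/2)_k\big)\le k/2.\tag{2.7}$$
This is clear for $k=1$. For $k\ge2$, note that $(d/2)_k$ divides $(d/2+k-1)!$ if $d$ is even, and divides $(d+2k-2)!$ in $\mathbb Z_p$ if $d$ is odd. Now use $v(n!)\le(n-1)/(p-1)$, together with $p\ge d+2\ge5$ in the odd case.

We claim that $v(c_{d+k-2})-v((d/2)_k)\ge d$ for all $k\geq1$.

- For $k=1$ this is (2.5).
- For $k=2$, the number $(d/2)_2$ is a unit unless $p=d+2$. In that case (2.5) applies to $c_d$.
- For $k\ge3$, the difference is at least $d+k-2-\lfloor k/2\rfloor\ge d$.

The difference also grows linearly in $k$. By (2.6), the tail lies in $p^d(M+\Delta_1\mathcal R)$. ∎

## 3. Comparison with cohomology

### 3.1. The motive

Put $w=d-1$ and $u_i=1-z_i^m$. Consider the smooth affine variety of dimension $w$
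$$Z_t=\{z\in\mathbb G_m^d:\ u_1\cdots u_d=t\}.$$
It carries an action of $\mu_m^d\rtimes\mathfrak S_d$. For each distinct rearrangement $\beta$ of $\alpha$, the function
$$G_\beta=\prod z_i^{-m\beta_i}=\prod(1-u_i)^{-\beta_i}$$
transforms by a character of $\mu_m^d$. Let $e$ be the sum of the projectors to these characters, multiplied by the sign projector of $\mathfrak S_d$. By the hypothesis on $\alpha$, the projector $e$ is self-adjoint, has rational coefficients and is defined over $\mathbb Q$. Define
$$\mathbb H_t=eH^w_c(Z_{t,\overline{\mathbb Q}},\mathbb Q_p).$$
In §3.5 we check that this is the usual hypergeometric representation.

Let $\theta_i=u_i\partial/\partial u_i$ and $\Omega=d\log u_2\wedge\dots\wedge d\log u_d$. Derivatives are always taken before restricting to $Z_t$. The fields $\theta_i-\theta_1$ are tangent to $Z_t$ and preserve $\Omega$, so
$$\big((\theta_i-\theta_1)g\big)\,\Omega\quad\text{is exact on }Z_t.\tag{3.1}$$
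Define $\rho_t(f)=\sum_\beta[f(\theta_1)G_\beta\,\Omega]$.

**Proposition 3.** *Let $K$ be a field of characteristic zero and let $t\in K^\times$. Then $eH^k_{\rm dR}(Z_t)=0$ for $k\ne w$, and $\rho_t$ induces an isomorphism*
$$K[x]/\Delta_tK[x]\simeq eH^w_{\rm dR}(Z_t).$$

*Proof.* Fix $\beta$. Let $N_i=(1-u_i)^{-\beta_i}K[u_i^{\pm1},(1-u_i)^{-1}]$, with $x$ acting as $\theta_i$. For large $n$, the coefficient of $u_i^n$ in an element of $N_i$ has the form $R(n)(\beta_i)_n/n!$ with $R\in K(x)$. This embeds $N_i$ in $K(x)$.

The element $(1-u_i)^{-\beta_i-k}$ gives a polynomial of degree $k$. Multiplication by $u_i^{-1}$ acts as $R(x)\mapsto R(x+1)(x+\beta_i)/(x+1)$. Hence the image of $N_i$ consists of the functions with at most simple poles, located among the points $-k$ and $k-\beta_i$ for $k\ge1$.

The $\beta$-part of the de Rham complex is the Koszul complex of the $\theta_i-\theta_1$ on the cokernel of the injective operator $u_1\cdots u_d-t$ on $\bigotimes_KN_i$. The $N_i$ are flat over $K[x]$. So this complex is quasi-isomorphic to
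$$tE-1:\mathcal N\to\mathcal N$$
in degrees $w-1$ and $w$, where
$$\mathcal N=\bigotimes\nolimits_{K[x]}N_i=N_1\cdots N_d\subset K(x),\qquad ER=R(x+1)\frac{\prod(x+\alpha_i)}{(x+1)^d}.$$

Since $(tE-1)(x^dR)=\Delta_tR$, there is a subcomplex $x^dK[x]\to K[x]$. The quotient complex is acyclic, as we check on its primary components.

- At the integers, $E$ maps the component at $-k$ isomorphically to the component at $-k-1$, for $k\ge0$. Only the source has a component at $0$. So $tE-1$ is triangular and bijective.
- At the points $k-\alpha_i$, source and target agree and $E$ is locally nilpotent. So $tE-1$ is again bijective.

As $\Delta_t$ is injective, the $\beta$-part has cohomology $K[x]/\Delta_tK[x]$, in degree $w$ only. Finally, $\mathfrak S_d$ acts on $\Omega$ by the sign. By (3.1), the sign part of the sum over all $\beta$ is the image of $\rho_t$. ∎

A basis of $K[x]/\Delta_tK[x]$ is $1,\dots,x^{d-1}$ for $t\ne1$, and $1,\dots,x^{d-2}$ for $t=1$.

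### 3.2. Good reduction

Let $(p,t)$ be good. Choose a smooth projective toric compactification $X/W$ of the torus $\{u_1\cdots u_d=t\}$ on which every $u_i$ extends to a morphism to $\mathbb P^1$. Let $D$ be the union of the toric boundary and the divisors $D_i=\{u_i=1\}$.

Any $d-1$ of the $u_i$ form a basis of the character lattice. At a boundary point, those $u_i$ which equal $1$ are therefore part of a system of coordinates on the torus orbit. It follows that $D$ has relative normal crossings, except at $o=(1,\dots,1)$ when $t=1$.

In that case, replace $X$ by its blow-up at $o$ and add the exceptional divisor $D_0$ to $D$. The strict transforms $D_i$ cut $D_0$ in hyperplanes in general position. So $D$ again has relative normal crossings.

The map $Z_t\to X\setminus D$ is a $\mu_m^d$-torsor, and $p\nmid m$. By Abhyankar's lemma, the normalization of $X$ in $Z_t$ is log smooth over $W$. Toroidal resolution [Ni] gives a smooth projective compactification $\overline Z_t/W$ whose boundary has relative normal crossings. All choices can be made equivariantly.

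We use the standard comparison theorems for such a pair [BC, Fa, Sh, Ya]:

- The de Rham cohomology of $Z_t$ maps isomorphically to the Monsky–Washnitzer cohomology $H_{\rm MW}$ of its special fibre.
- The $p$-adic étale cohomology of $Z_t$ is crystalline. Its filtered Frobenius module is the de Rham cohomology, with the Hodge filtration $F^\bullet$ and the Frobenius $\varphi$ of $H_{\rm MW}$.

### 3.3. Frobenius

In this subsection $t\in W^\times$ is arbitrary. The function $\theta_i^k(1-u_i)^{-\beta_i}$ is $(1-u_i)^{-\beta_i}$ times an integral polynomial of degree at most $k$ in $1/(1-u_i)$. Thus $K(\theta_1,\dots,\theta_d)G_\beta$ is overconvergent for every overconvergent series $K$. In particular, $\rho_t$ extends to a map $\mathcal R\to H^w_{\rm MW}$.

By (3.1), the class of $K(\theta)G_\beta\,\Omega$ depends only on $K(x,\dots,x)$. Apply this to the identity
$$R(\theta_1)\,\theta_1\cdots\theta_d\,G_\beta=u_1\cdots u_d\,R(\theta_1+1)\prod(\theta_i+\beta_i)\,G_\beta .$$
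It gives $\rho_t(\Delta_t\mathcal R)=0$.

Let $\phi:Z_t^\dagger\to Z_{\sigma t}^\dagger$ be the $W$-linear lift of Frobenius to the weak completions given by
$$\phi^*u_1=\kappa^{-1}u_1^p,\qquad\phi^*u_i=u_i^p\ \ (i>1),\qquad\phi^*z_i=z_i^p\Big(\frac{1-\phi^*u_i}{(1-u_i)^p}\Big)^{1/m}.$$
On cohomology $\phi^*$ is bijective, and $\varphi\rho_t(f)=\phi^*\rho_{\sigma t}(\sigma f)$.

**Proposition 4.** *For $f\in\mathcal R$ we have $\phi^*\rho_{\sigma t}(Uf)=p^w\rho_t(f)$.*

*Proof.* For $\mathbf a\in\{0,\dots,p-1\}^d$ put
$$K_{\mathbf a}=\kappa^{x_1}f(a_1+px_1)\prod_ig_{\beta_i,a_i}(px_i).$$
Then
$$f(\theta_1)G_\beta=\sum_{\mathbf a}u^{\mathbf a}\,\phi^*\big(K_{\mathbf a}(\theta)G_{\beta'}\big).\tag{3.2}$$
Indeed, after division by $G_\beta$, both sides lie in the weak completion of $W[u_i,(1-u_i)^{-1}:1\le i\le d]$. That ring embeds in $W[[u_1,\dots,u_d]]$, where (3.2) is (2.2) read coefficient by coefficient.

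Next, for any $g$,
$$(\theta_i-\theta_1)(u^{\mathbf a}\phi^*g)=u^{\mathbf a}\phi^*\big((a_i-a_1+p\theta_i-p\theta_1)g\big).$$
If $a_i\ne a_1$, then $a_i-a_1+px_i-px_1$ has an overconvergent inverse. So the $\mathbf a$-term of (3.2), multiplied by $\Omega$, is exact.

The remaining terms have $\mathbf a=(a,\dots,a)$, and then $u^{\mathbf a}=t^a$ on $Z_t$. For these, $\sum_at^aK_{\mathbf a}(x,\dots,x)=Uf$. Now sum over $\beta$ and use $\phi^*\Omega=p^w\Omega$. ∎

### 3.4. The Hodge filtration

Until §5, let $W=\mathbb Z_p$ and let $(p,t)$ be good. Write $\Delta=\Delta_t$. Identify $H=M[1/p]$ with $eH^w_{\rm dR}(Z_t)$ through $\rho_t$.

Since $\rho_t$ kills $\Delta\mathcal R$ and is injective on $M$, the sum $M+\Delta\mathcal R$ is direct. Proposition 2 thus defines a map $U_0:M\to M^+$ by
$$Uf\in U_0f+p^d\Delta\mathcal R.\tag{3.3}$$
By Proposition 4, $U_0=p^w\varphi^{-1}$ on $H$.

**Proposition 5.** *The space $F^{w-l}H$ is spanned by the $x^i$ with $h_i\le l$. Moreover $U_0M=M^+$.*

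*Proof.* We first prove that $x^i\in F^{w-h_i}$, working over $\mathbb C$. Fix $\beta$. Let $\mathcal L$ be the line bundle on $X$ of locally bounded meromorphic multiples of $G_\beta$. Its connection has logarithmic poles, with residues in $[0,1)$.

For $l\ge0$, let $\mathcal L_l$ be the sum of the sheaves $\mathcal L(D+D')$, where $D'$ runs over effective divisors supported on $D$ with total multiplicity at most $l$. Put $\mathcal L_l=0$ for $l<0$. By Deligne's theorem on the pole order filtration [De, II.3.13], the complex
$$\mathcal P_l=\big(\cdots\to\Omega_X^{w-1}\otimes\mathcal L_{l-1}\to\Omega_X^w\otimes\mathcal L_l\big)$$
is quasi-isomorphic to $\Omega_X^{\ge w-l}(\log D)\otimes\mathcal L$. Sections of the latter pull back to logarithmic forms on $\overline Z_t$. Hence the hypercohomology of $\mathcal P_l$ maps into $F^{w-l}$.

Let $\eta=\theta_1^iG_\beta\,\Omega$. The function $\theta_1^i(1-u_1)^{-\beta_1}$ is bounded near $u_1=0$ and $u_1=\infty$. So, away from $D_0$, the form $\eta$ is a section of $\Omega_X^w\otimes\mathcal L(D+iD_1)$. This proves the claim for $t\neq1$.

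Let $t=1$. Near $o$ use the functions $y_k=\log u_k$, whose sum is zero. Then
$$\eta=c(y)\,y_1^{-i}\prod y_k^{-\beta_k}\,dy_2\wedge\dots\wedge dy_d$$
with $c$ holomorphic. Its homogeneous components $\eta_n$, for $n\ge0$, have degree $\lambda_n=n-i+d/2-1$. Those with $\lambda_n\ge0$ sum to a section of $\Omega_X^w\otimes\mathcal L_i$ near $D_0$. If $i<\lfloor d/2\rfloor$ there are no others, and the claim follows.

Otherwise let $\xi$ be the Euler field, and put $\mu=\sum_{\lambda_n<0}\iota_\xi\eta_n/\lambda_n$. Then $d\mu=\sum_{\lambda_n<0}\eta_n$. Take $\eta$ on $X\setminus D_0$, take $\eta-d\mu$ near $D_0$, and take $\mu$ on the overlap. On the overlap, $\mu$ is a section of $\Omega_X^{w-1}\otimes\mathcal L_i$. These data form a Čech cocycle in $\mathcal P_{i+1}$ representing $[\eta]$. As $h_i=i+1$, the claim follows.

Let $t_H$ be the sum of the jumps of the filtration on $H$. The claim gives $t_H\ge\sum(w-h_i)$. On the other hand, $U_0M\subset M^+$ gives
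$$v(\det\varphi)=w\delta-v(\det U_0)\le\sum(w-h_i).$$
Weak admissibility of $H$ gives $t_H=v(\det\varphi)$. So both inequalities are equalities, which proves both assertions. ∎

### 3.5. Traces

On $B=\mathbb Q_p\langle x\rangle$, an operator $f\mapsto g(x)f(a+px)$ is completely continuous. It is triangular in the powers of $x-x_a$, where $x_a=a/(1-p)$, so its trace is $g(x_a)/(1-p)$.

The division estimates of Proposition 2 factor $U$ as a completely continuous map $B\to H\oplus B$ followed by $(f,R)\mapsto f+\Delta R$. The composite in the other order is block triangular, with diagonal blocks $U_0$ and $U'$. Hence
$$\operatorname{tr}U_0=\operatorname{tr}U-\operatorname{tr}U'=\frac1{1-p}\Big(\sum_{a=0}^{p-1}\omega(t)^ag_a(px_a)-p^d\Big),$$
where $\omega$ is the Teichmüller character. By (2.2) and the definition of $\Gamma_p$,
$$g_{\beta,a}(px_a)=\frac{\Gamma_p(\beta+x_a)\Gamma_p(1)}{\Gamma_p(\beta)\Gamma_p(1+x_a)}\cdot\begin{cases}1,&a\le b,\\ p(\beta'+x_a),&a>b.\end{cases}$$
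The term $a=p-1$ equals $p^d$ and cancels. In the other terms, use $p(\beta'+x_a)=\beta+x_a+b-a$ together with the functional and reflection equations of $\Gamma_p$. This gives McCarthy's function [Mc], term by term:
$$\operatorname{tr}U_0={}_dG_d\!\left[\begin{matrix}\alpha_1&\cdots&\alpha_d\\0&\cdots&0\end{matrix}\,\Big|\,t^{-1}\right]_p.\tag{3.4}$$

The $e$-part of the cohomology lies in a single degree. The étale and Monsky–Washnitzer trace formulas therefore show that (3.4) is also the trace of geometric Frobenius at $p$ on each $\ell$-adic realization, $\ell\ne p$. These are the traces that define the hypergeometric motive.

As $t$ varies, $\mathbb H_t$ is the stalk of a multiplicative convolution of Kummer sheaves. This is Katz's geometrically irreducible hypergeometric sheaf, a middle extension at $1$ [Ka]. Such a sheaf is determined by its traces, so the choice of model does not matter.

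## 4. Hodge gaps

Let $V\subset H$ be stable under $U_0$, and let $J$ be the set of degrees of its nonzero elements. Write $h(J)=\sum_{i\in J}h_i$. By Proposition 5, weak admissibility of $H$ says that
$$v(\det U_0|V)\le h(J).\tag{4.1}$$
Equality holds exactly when $V$ comes from a subrepresentation of $eH^w(Z_t)$ [CF].

By Poincaré duality, these subrepresentations are the $Q^\vee(-w)$ for quotients $Q$ of $\mathbb H_t$. The Hodge–Tate weights of $Q$ are then the $h_i$ with $i\in J$. The map $U_0|V$ is the transpose of the crystalline Frobenius of $Q$.

The next lemma is a case of strictness in Fontaine–Laffaille theory. We give a direct proof, which needs no bound on $p$.

**Lemma 6.** *Suppose that equality holds in (4.1). Then $V\cap M$ has a basis $(P_i)_{i\in J}$ with $P_i$ monic of degree $i$, and*
$$U_0(V\cap M)\subset\bigoplus_{i\in J}p^{h_i}\mathbb Z_pP_i.$$

*Proof.* By Proposition 5, $U_0=\mathrm{diag}(p^{h_i})\,C$ with $C\in\mathrm{GL}(M)$. Let $\xi$ generate the top exterior power of $V\cap M$. It is a primitive vector. Its Plücker coordinate $\xi_I$ vanishes unless $I\le J$ termwise.

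The vector $C\xi$ is also primitive. Up to a common unit, its coordinates are $p^{h(J)-h(I)}\xi_I$. All of these with $I\ne J$ are divisible by $p$, so $\xi_J$ is a unit.

Thus projection to the coordinates in $J$ is an isomorphism $V\cap M\to\mathbb Z_p^J$. Let $P_i$ correspond to the $i$-th standard vector. Its degree belongs to $J$, so it is monic of degree $i$. The last assertion follows by reading off the $J$-coordinates of elements of $V\cap M^+$. ∎

**Proof of Theorem A.** Let $V$ correspond to $Q$, and let $P$ be the $P_i$ of least degree. By (2.4), (3.3) and the Cayley–Hamilton theorem,
$$\sum c_kU^kP\in p^d\Delta\mathcal R.$$
Applying $S_N$ and (2.1) proves (a).

Put $L=(V\cap M)\oplus\Delta\mathcal R$. Since $r\le d$, Lemma 6 gives
$$UL\subset p^j\mathbb Z_pP+p^rL.\tag{4.2}$$
In the basis $(P_i)$, all diagonal entries of $U_0|V$ other than the one at $P$ are divisible by $p^r$. Hence $UP\in a_pP+p^rL$. Applying $S_1$ proves (b).

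Suppose that $v(a_p)=j$. The reduction of $p^{-j}U_0|V$ modulo $p$ has rank one and nonzero trace. Hensel's lemma gives a unique eigenvalue $\gamma\in\mathbb Z_p$ of valuation $j$.

Choose a surjective linear form $\ell:L\to\mathbb Z_p$ that vanishes on $\Delta\mathcal R$ and satisfies $\ell U=\gamma\ell$. By (4.2), $\ell(P)$ is a unit. So, with $L_0=\ker\ell$,
$$L_0\cap(\mathbb Z_pP+p^rL)=p^rL_0.$$
It follows from (4.2) that $UL_0\subset p^rL_0$ and $(U-\gamma)P\in p^rL_0$. Writing $N=p^sN_0$ with $p\nmid N_0$, we obtain
$$S_{pN}(P)-\gamma S_N(P)=S_{N_0}\big(U^s(U-\gamma)P\big)\in p^{r(s+1)}\mathbb Z_p.$$
This proves (c). ∎

**Proof of Theorem B.** The eigenvalues $\gamma_i$ of $U_0$ lie in $\mathbb Z_p$ and have distinct valuations $h_i<d$. Since $U'$ is divisible by $p^d$, a geometric series inverts $\gamma_i-U'$ on $B$. The inverse preserves $\mathcal R[1/p]$, because $U'B\subset\mathcal R[1/p]$. Hence each eigenvector of $U_0$ lifts to an eigenfunction of $U$ in $H\oplus\Delta\mathcal R[1/p]$.

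We may therefore write $(U-\gamma)1=\sum f_i+\Delta R$ with $Uf_i=\gamma_if_i$. Apply $S_{p^sN}$ with $N$ fixed. By the hypothesis and (2.1),
$$\sum_i\gamma_i^sS_N(f_i)=O(p^{rs})\qquad(s\to\infty).$$
The valuations of the $\gamma_i$ are distinct, so $S_N(f_i)=0$ whenever $h_i<r$. This holds for all $N$, so these $f_i$ vanish.

Let $V'$ be the sum of the eigenlines of $U_0$ with $h_i\ge r$. We have shown that $V=\mathbb Q_p\cdot1+V'$ is stable. By (4.1), the degree set of $V'$ must be $\{i:h_i\ge r\}$. The degree set of $V$ is obtained by adjoining $0$, and $U_0$ acts on $V/V'$ by the unit $\gamma$. Thus equality holds in (4.1) for $V$, which gives the required quotient. ∎

**Proof of Corollary C.** (1) The weight filtration on $H^w_c$ has weights at most $w$. So the pure part of weight $w$ is a quotient of $\mathbb H_t$, and so is the realization $Q$ of any direct summand of the pure motive. Apply Theorem A with $j=0$. By (b), $a_p$ is a unit when $S_p(1)$ is. By (c) and induction, every $S_{p^s}(1)$ is a unit and (1.1) holds.

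(2) In the fourteen cases, the trace (3.4) is $a_p(f)+\chi(p)p$, where $f$ is a newform of weight 4 and $\chi^2=1$ [LTYZ]. For $d=6$ and $\alpha=(\frac12,\dots,\frac12)$, it is
$$a_p(f_6)+p\,a_p(f_4)+\Big(\frac{-1}p\Big)p^2,$$
where $f_4$ is the newform of weight 4 and level 8 [FOP; see also OSZ].

The Galois representations $V_f$ of these newforms are irreducible. By Chebotarev's theorem, the pure part is $V_f$ in the first case. In the second case it has the two constituents $V_{f_6}$ and $V_{f_4}(-1)$.

The pure part is the image of $\mathbb H_1$ in the cohomology of a smooth projective compactification over $\mathbb Q$. A polarization makes it self-dual up to twist. So if $V_{f_6}$ is a subrepresentation, it is also a quotient. If it is not a subrepresentation, it is already a quotient. In all cases we obtain a quotient with Hodge–Tate weights $0$ and $d-1$, and Theorem A applies.

(3) Theorem A(b) for $Q=V_{f_6}$ gives (1.2) for $p\ge7$. For $p=3$ and $p=5$, the sum is congruent modulo $p^5$ to $266969/2^{18}$, and
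$$266969-20\cdot2^{18}=-3^5\cdot20477,\qquad266969+74\cdot2^{18}=5^5\cdot6293.\qquad∎$$

## 5. Proof of Theorem D

Now $d=3$. Write $\theta=t\,d/dt$. We use the classical modular parametrization [Co]:

- On $\mathbb C\setminus\{0,1\}$, the period ratio $\tau$ is multivalued and holomorphic, with values in the upper half-plane.
- The functions $F,\tau F,\tau^2F$ are a fundamental system of solutions of the hypergeometric equation. Their $\mathbb Q$-span is the $\mathbb Q$-span of the branches of $F$.
- As a function of $\tau$, $F^2$ is a modular form of weight 4 with rational Fourier coefficients.

In particular, $F$ and $\theta\tau$ do not vanish at $t\ne0,1$, since the Wronskian does not. A CM value $t$ is algebraic.

**Lemma 7.** *The class $\rho_t(P)$ is a rational multiple of the first Chern class of a line bundle on $Z_{t,\overline{\mathbb Q}}$.*

*Proof.* The compactification of §3.2 works in families, so the $Z_t$ form a topological fibration over $\mathbb C\setminus\{0,1\}$. For small $t$, consider the cycle $|u_1|=|u_2|=|u_3|=|t|^{1/3}$ with all $z_i$ near $1$. The integral of $G_\beta\Omega$ over it is $(2\pi i)^2F$.

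The periods of $\rho_t(1)$ over rational cycles form a space of functions that is stable under monodromy and has dimension at most three. This space is therefore
$$(2\pi i)^2(\mathbb QF+\mathbb Q\tau F+\mathbb Q\tau^2F).$$
Since $\theta_1$ lifts $\theta$, applying $\theta$ gives the corresponding periods of $\rho_t(x)$.

At the given point $t$, choose $P_0=a_0+b_0x\in\mathbb C[x]$ such that
$$a_0F+b_0\theta F=\frac1{2\pi i},\qquad b_0F\,\theta\tau=\frac{\bar\tau-\tau}{4\pi i}.$$
Then
$$2\pi i\,P_0(\theta)(F,\tau F,\tau^2F)=\Big(1,\ \frac{\tau+\bar\tau}2,\ \tau\bar\tau\Big),$$
and this vector is rational because $\tau$ is imaginary quadratic. So all periods of $\rho_t(P_0)$ lie in $2\pi i\mathbb Q$.

Apply Proposition 5 at any good prime that splits completely in $\mathbb Q(t)$. It shows that $\rho_t(P_0)\in F^1$, and that the Hodge filtration on $eH^2(Z_t)$ has jumps $0,1,2$. The weights of this mixed Hodge structure thus have average $2$. They are all at least $2$, since $Z_t$ is smooth. Hence it is pure.

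It follows that $\rho_t(P_0)$ lifts to a Hodge class on $\overline Z_t$. By the Lefschetz $(1,1)$-theorem, it is a rational multiple of the Chern class of a line bundle, which we may take to be defined over $\overline{\mathbb Q}$. By Proposition 3, $P_0\in\overline{\mathbb Q}[x]$.

Suppose that $P$ and $P_0$ are not proportional. Then their two series give $F(t)\in\overline{\mathbb Q}/\pi$. The theory of complex multiplication gives $F(t)\in\overline{\mathbb Q}^\times(\varpi/\pi)^2$, where $\varpi$ is a nonzero period of a CM elliptic curve over $\overline{\mathbb Q}$. This contradicts Chudnovsky's theorem that $\varpi$ and $\pi$ are algebraically independent [Ch].

So $P$ is a multiple of $P_0$. Comparing the two sums shows that the multiple is rational. ∎

Now fix the $p$-adic embedding. The line bundle is defined over a finite extension of $W[1/p]$. It extends over the ring of integers of that field, because $Z_t$ is smooth over that ring and hence regular. This holds even if $t\equiv1\pmod p$.

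Under specialization, its de Rham Chern class maps to the rigid Chern class of its reduction. Frobenius multiplies the latter by $p$ [Pe, CCM]. Thus
$$\varphi\rho_t(P)=p\,\rho_t(P)\quad\text{in }H^2_{\rm MW}.\tag{5.1}$$

**The case $t\not\equiv1\pmod p$.** Proposition 4 and (5.1) give $\rho_{\sigma t}(UP-p\,\sigma P)=0$. By Proposition 2 and the injectivity of $\rho_{\sigma t}$ on $M$,
$$UP-p\,\sigma P\in p^3\Delta_{\sigma t}\mathcal R.$$
Apply $S_N(\,\cdot\,;\sigma t)$. The theorem follows from (2.1) and (2.4).

**The case $t\equiv1\pmod p$.** We move to the fibre at $1$. Put $f=t^xP\in\mathcal R$, so that $S_N(P;t)=S_N(f;1)$. The substitution
$$u_1\mapsto tu_1,\qquad z_1\mapsto z_1\Big(\frac{1-tu_1}{1-u_1}\Big)^{1/m}$$
defines an isomorphism $Z_1^\dagger\simeq Z_t^\dagger$ that lifts the identity. Comparing power series as in (3.2) shows that it pulls $\rho_t(P)$ back to $\rho_1(f)$.

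From now on, $U$, $\Delta$, $M=W+Wx$ and $M^+=W+p^2Wx$ refer to the parameter $1$. By (5.1) and Proposition 4,
$$\rho_1(Uf-p\,\sigma f)=0.\tag{5.2}$$

Let $\epsilon=\min(1,v(b))$ and write $f=\sum c_ix^i$. For $i\ge2$ we have $v(c_i)\ge\epsilon+i-1-v(i!)$. Since $p\ge5$, (2.7) gives
$$v(c_i)-v\big((3/2)_{i-1}\big)\ge\epsilon+\frac{i-1}4.$$
Valuations here are integers, so (2.6) yields
$$f=f_0+p^{1+\epsilon}\Delta R,\qquad f_0\in M,\quad f_0\equiv P\pmod p,\quad R\in\mathcal R.$$

By Proposition 2, $Uf_0=f_1+p^3\Delta R_1$ with $f_1\in M^+$ and $R_1\in\mathcal R$. By (5.2), $f_1=p\,\sigma f_0$. Comparing coefficients of $x$ shows that $p\mid b$, so $\epsilon=1$. Therefore
$$Uf-p\,\sigma f=p^3\Delta R_1+p^2\Delta U'R-p^3\Delta\sigma R\in p^3\Delta\mathcal R.$$
Applying $S_N(\,\cdot\,;1)$ completes the proof. ∎
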